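\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,stmaryrd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\curl}{\operatorname{curl}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\dev}{\operatorname{dev}}
\newcommand{\sym}{\operatorname{sym}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\bsig}{\boldsymbol\sigma}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\bg}{\boldsymbol g}
\newcommand{\bn}{\boldsymbol n}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\bq}{\boldsymbol q}
\newcommand{\br}{\boldsymbol r}
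\newcommand{\bs}{\boldsymbol s}
\newcommand{\bv}{\boldsymbol v}
\newcommand{\bw}{\boldsymbol w}
\newcommand{\bz}{\boldsymbol z}
\newcommand{\tn}[1]{\interleave #1\interleave}

\begin{document}
\title[Tensor-Valued Stokes Equation on Convex Domains]{Full Regularity on Convex Domains and Unconditional Error Estimates for a Generalized Tensor-Valued Stokes Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The error estimates of Gu and Huang for their nonconforming linear element method for a generalized tensor-valued Stokes equation assume a regular solution. Their $L^2$ estimate also assumes $H^4$ regularity for the triharmonic equation and a Gaffney inequality for traceless tensors. Both hypotheses are proved here on every bounded convex domain. The first is a special case of $H^{m+1}$ regularity for the Dirichlet problem for $(-\Delta)^m$, which is obtained for all $m$ and in all dimensions. As a result, on convex polyhedra the method has order one in the energy norm and order two in $L^2$ for every square integrable load. Both rates are shown to fail on every nonconvex polyhedron, where the method nevertheless remains quasi-optimal. The error estimates for the associated decoupled method for the triharmonic equation become unconditional on convex polyhedra as well.
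\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^3$ be a bounded contractible Lipschitz polyhedron, and write $\mathbb S$ and $\mathbb T$ for the symmetric and the traceless $3\times3$ matrices. Given $\bg\in L^2(\Omega;\mathbb S)$, the generalized tensor-valued Stokes equation asks for $\bsig\in H_0^1(\Omega;\mathbb S)$, $\bp\in H_0(\div,\Omega;\mathbb T)$ and $\br\in H^1(\Omega;\R^3)/\mathrm{RT}$ with
\begin{equation}\label{stokes}
-\Delta\bsig+\sym\curl\bp=\bg,\qquad \curl\bsig+\dev\grad\br=0,\qquad \div\bp=0,
\end{equation}
where $\mathrm{RT}=\{ax+b: a\in\R,\ b\in\R^3\}$. This system appears when the triharmonic equation is split into problems of lower order \cite{ChenHuang2018,Gallistl2017}.

Gu and Huang \cite{GuHuang} approximate $\bsig$ and $\br$ by nonconforming linear elements and $\bp$ by piecewise constants. With an exact load, their Theorems 3.8 and 3.12 read
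\begin{equation}\label{intro:GH}
\begin{aligned}
|\bsig-\bsig_h|_{1,h}+\|\bp-\bp_h\|+\tn{\br_h}_{1,h}&\lesssim h(|\bsig|_2+|\bp|_1),\\
\|\bsig-\bsig_h\|&\lesssim h^2(|\bsig|_2+|\bp|_1).
\end{aligned}
\end{equation}
The right-hand sides are assumed to be finite. The second estimate rests on two more hypotheses, which are not verified there for any domain:
\begin{align}
\|u\|_4&\lesssim\|\bg\| &&\text{if } u\in H_0^3(\Omega),\ -\Delta^3u=\div\div\bg,\label{H1}\\
\|\bq\|_1&\lesssim\|\div\bq\|+\|\sym\curl\bq\| &&\text{if }\bq\in X(\Omega),\label{H2}
\end{align}
where $X(\Omega):=\{\bq\in H_0(\div,\Omega;\mathbb T):\sym\curl\bq\in L^2(\Omega;\mathbb S)\}$. The estimates for the more recent method of arbitrary order in \cite{GuHuang2} also assume regularity of the solution and of the dual problem.

We remove all the assumptions behind \eqref{intro:GH}. Theorem~\ref{thm:poly} shows that, for every $m\ge1$ and every bounded convex domain $\Omega\subset\R^d$,
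\begin{equation}\label{intro:poly}
(-\Delta)^m:H^{m+1}(\Omega)\cap H_0^m(\Omega)\to H^{1-m}(\Omega)\quad\text{is an isomorphism}.
\end{equation}
This contains \eqref{H1}. Theorem~\ref{thm:gaffney} shows that \eqref{H2} holds on every bounded convex domain in $\R^3$. In neither theorem does the domain have to be smooth or polyhedral. On a convex polyhedron we deduce (Theorem~\ref{thm:main}) that for every $\bg\in L^2(\Omega;\mathbb S)$
\begin{equation}\label{intro:main}
|\bsig-\bsig_h|_{1,h}+\|\bp-\bp_h\|+\tn{\br_h}_{1,h}\lesssim h\|\bg\|,\qquad
\|\bsig-\bsig_h\|\lesssim h^2\|\bg\|.
\end{equation}
The class of polyhedra cannot be enlarged. By Theorem~\ref{thm:converse}, each of \eqref{H1}, \eqref{H2} and the two estimates in \eqref{intro:main} is equivalent to the convexity of the polyhedron. Without convexity, the error is still bounded by the best-approximation error and the oscillation of the load (Theorem~\ref{thm:quasi}).

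For $m=1$, \eqref{intro:poly} is Kadlec's theorem \cite{Kadlec}. For $m=2$ it is known on convex polygons and polyhedra; we refer to \cite{Dauge,KMR,MR} for this and for corner singularities of higher order equations. On general convex domains, Mayboroda and Maz'ya \cite{MM} proved the boundedness of the Hessian of a biharmonic function with zero Dirichlet data. We know of no earlier proof of \eqref{intro:poly} for $m\ge3$ on three-dimensional convex polyhedra, or for $m\ge2$ on general convex domains. The case $m=d=2$ amounts to $H^2$ regularity for the planar no-slip Stokes problem, cf.\ \cite[Problem 4.8]{Tolksdorf}. The analogue of \eqref{H2} for vector fields is classical \cite{ABDG}, and the identity behind it has been applied to the rows of a stress tensor for Neumann problems of Stokes type \cite{Tolksdorf,GengShen}. That alone does not give \eqref{H2}, because the skew part of $\curl\bq$ cannot be absorbed pointwise.

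Each of our two regularity proofs excludes certain singular exponents on convex cones, in the framework of Kondrat'ev \cite{Kondratiev}. For the polyharmonic operator we use spherical harmonics and the imaginary part of the form of the pencil, in the spirit of \cite[Chapter 7]{KMR}. We then use that a convex domain is almost conical at all but boundedly many scales. The counting of scales in Section~\ref{sec:poly} is borrowed from the quantitative stratification of Cheeger and Naber \cite{CheegerNaber}. These arguments use compactness, so the constants are not explicit. The quasi-optimality proof follows the approach through conforming companions in \cite{Gudi,CGS,VZ}.

Section~\ref{sec:prelim} collects facts about convex sets and cones. Sections~\ref{sec:poly} and~\ref{sec:gaffney} prove \eqref{intro:poly} and \eqref{H2}. The finite element method is analyzed in Section~\ref{sec:fem}, and Section~\ref{sec:tri} draws the consequences for the triharmonic equation.

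\section{Convex Domains and Cones}\label{sec:prelim}
This section fixes the notation and recalls the tools common to both regularity proofs.

\subsection{Notation}
We write $(\cdot,\cdot)_D$, $\|\cdot\|_D$ and $\|\cdot\|_{k,D}$ for the inner product of $L^2(D)$ and the norms of $L^2(D)$ and $H^k(D)$, and put $|u|_{k,D}=\|\nabla^ku\|_D$. The domain is omitted when it is clear, and $H^{-k}$ is the dual of $H_0^k$. Complex inner products are conjugate linear in the second argument. Differential operators act on matrices row by row, $q_{ij,k}=\partial_kq_{ij}$, and $\dev$ is the traceless part. A field in $H_0(\div,\Omega;\mathbb T)$ has a square integrable divergence and satisfies $\bq\bn=0$ on $\partial\Omega$.

The open $r$-neighborhood of a set $S$ is $N_r(S)$. We put $\Omega_r(x)=\Omega\cap B_r(x)$, omit the center when it is $0$, and set $\rho(x)=\operatorname{dist}(x,\partial\Omega)$. The notation $A\lesssim B$ stands for $A\le CB$.

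\subsection{Convex domains}
For an open convex set $\Omega\subset\R^d$, $d\ge2$, and $x\in\partial\Omega$, let
\[
\Theta(x,r):=|\Omega_r(x)|/|B_r|\le\tfrac12 .
\]
Fix $c_0>0$ and let $\cK$ be the class of open convex sets with $\Theta(x,2)\ge c_0$ for all $x\in\partial\Omega$. Constants in statements about $\cK$ may depend on $c_0$, but not on the member of $\cK$. The \emph{spine} of a convex cone $K$ is the linear space of all $x$ with $K+\R x=K$. We use the following elementary facts.

\begin{enumerate}
\item[(C1)] The sets $(\Omega-x)/r$ decrease with $r$. Hence $\Theta(x,\cdot)$ is nonincreasing, and $\cK$ is stable under dilations by factors at least $1$. If $\Theta(x,1)=\Theta(x,2)$, then $\Omega$ coincides in $B_2(x)$ with a cone with vertex $x$. If this holds at $0$, with cone $K$, and also at some $x\in B_1$, then $x$ lies in the spine of $K$. Indeed, both $y\cdot\nabla$ and $(y-x)\cdot\nabla$ annihilate $1_K(y)$ near $0$.
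\item[(C2)] By Blaschke's selection theorem, any sequence $\Omega^j\in\cK$ with $0\in\partial\Omega^j$ has a subsequence converging to some $\Omega\in\cK$. The closures and the boundaries converge locally in the Hausdorff sense, and $1_{\Omega^j}\to1_\Omega$ locally uniformly off $\partial\Omega$.
\item[(C3)] Given $\varepsilon>0$, if $\Theta(0,1)$ is close enough to $\frac12$, then $\Omega$ coincides in $B_{1/2}$ with the epigraph of an $\varepsilon$-Lipschitz function over a supporting hyperplane at $0$. Indeed, this function is convex and uniformly small on the ball of radius $\frac34$.
\end{enumerate}

On a convex set we have Hardy's inequality $\|v/\rho\|\le2|v|_1$ for $v\in H_0^1(\Omega)$. For $\Omega\in\cK$ and $x\in\partial\Omega$, the convex sets $D=\Omega_1(x)$ and $D=\Omega_{1/2}(x)$ contain balls of a fixed radius. They therefore have uniformly bounded $H^1$ extension operators, and $\|f-\bar f\|_D\lesssim\|\nabla f\|_{-1,D}$ holds uniformly, where $\bar f$ is the mean value (the dual form of \cite[Lemma III.3.1]{Galdi}). Combining this with Hardy's inequality, and for $d=3$ with $\nabla\div\bv=\frac32\div(\dev\grad\bv)^{\intercal}$, gives
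\begin{equation}\label{korn}
\|f-\bar f\|_D\lesssim\|\rho\nabla f\|_D,\qquad
\inf_{\bw\in\mathrm{RT}}\|\bv-\bw\|_{1,D}\lesssim\|\dev\grad\bv\|_D .
\end{equation}

\subsection{Operator pencils}
Let $K\subset\R^n$ be an open Lipschitz cone with $\overline K\ne\R^n$, let $G=K\cap S^{n-1}$, and write $r=|x|$. We consider two problems:
\begin{enumerate}
\item[(D)] $H=H_0^m(G)$ and $a(u,v)=(\nabla^mu,\nabla^mv)_K$;
\item[(N)] $K\subset\R^3$ is convex, $m=1$, $H=H^1(G;\mathbb C^3)$ and $a(u,v)=(\dev\grad u,\grad v)_K$.
\end{enumerate}
A test function is a finite sum of products $\chi(r)\phi$ with $\chi\in C_0^\infty(0,\infty)$ and $\phi\in H$. Let $V_\beta$ be the completion of the test functions in the norm
\[
\|u\|_{V_\beta}^2=\sum_{j\le m}\|r^{\beta-m+j}\nabla^ju\|_K^2 .
\]
The form $a$ is coercive on $V_0$. For (D) this follows from the Poincar\'e inequality on $G$. For (N) it follows from Hardy's inequality along rays and from \eqref{korn} rescaled to $K_R$, $R\to\infty$.

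Under the substitution $r=e^t$, $u=r^{m-n/2}U$, the norm of $V_\beta$ becomes equivalent to $\|e^{\beta t}U\|_{m,\R\times G}$, and $a$ becomes translation invariant. Replacing $\partial_t$ by $\mu$ in the associated operator gives a polynomial pencil $\cA(\mu):H\to H'$, and $\cA(\mu)-\cA(0)$ is compact. Put $\|\phi\|_{(\mu)}^2=\sum_{j\le m}(1+|\mu|)^{2(m-j)}\|\phi\|_{j,G}^2$. Then
\begin{equation}\label{coercive}
\Re\langle\cA(\mu)\phi,\phi\rangle\gtrsim\|\phi\|_{(\mu)}^2
\quad\text{if }\Re\mu=0,\text{ or if }|\Re\mu|\le2\text{ and }|\mu|\text{ is large}.
\end{equation}
The first case is coercivity and Plancherel's theorem. The second follows because $\cA(\mu)-\cA(i\Im\mu)$ has norm $O(|\mu|^{-1})$ with respect to $\|\cdot\|_{(\mu)}$. Thus $\cA(\mu)^{-1}$ is meromorphic, and its poles are the eigenvalues of the pencil.

A \emph{power solution} with exponent $\mu$ is a finite sum $u=r^{m-n/2+\mu}\sum_k\phi_k\log^kr$, $\phi_k\in H$, such that $a(u,v)=0$ for all test functions $v$. These solutions form a space whose dimension is the algebraic multiplicity of $\mu$ \cite[Chapter 1]{KMR}. We need the following variational form of Kondrat'ev's theorem.

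\begin{lemma}\label{lem:kondratiev}
Let $0<\beta\le2$, and suppose that no eigenvalue has real part $\beta$. Let $u\in V_0$ satisfy $|a(u,v)|\le\Lambda\|v\|_{V_\beta}$ for all test functions $v$. Then $u=u_1+u_2$, where $u_2$ is a sum of power solutions with $0<\Re\mu<\beta$ and
\[
\|u_1\|_{V_{-\beta}}\le C(m,n)\,\Lambda\sup_{\Re\mu=\beta}\|\cA(\mu)^{-1}\|<\infty .
\]
The operator norm refers to $\|\cdot\|_{(\mu)}$ and its dual.
\end{lemma}
\begin{proof}
The right-hand side $f$ of the equation for $U$ satisfies $f,\,e^{-\beta t}f\in(H^m)'$ on the cylinder. Its Laplace transform $\hat f(\mu)=\int e^{-\mu t}f\,dt$ is therefore holomorphic for $0<\Re\mu<\beta$, and uniformly square integrable on vertical lines up to the boundary of this strip. On $\Re\mu=0$ we have $\hat U=\cA^{-1}\hat f$. By \eqref{coercive} the inversion integral can be moved to $\Re\mu=\beta$. The residues give $u_2$, and Plancherel's theorem bounds the remaining integral.
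\end{proof}

\section{Regularity of the Polyharmonic Equation}\label{sec:poly}
In this section we prove \eqref{intro:poly}. Every load in $H^{1-m}(\Omega)$ is represented by an $L^2$ tensor field $F$ of comparable norm, so we study $u\in H_0^m(\Omega)$ with
\begin{equation}\label{poly}
(\nabla^mu,\nabla^mv)=(F,\nabla^{m-1}v),\qquad\forall\,v\in H_0^m(\Omega).
\end{equation}
Functions are extended by zero outside $\Omega$. We call $u\in H^m(O)$ a \emph{null solution} in an open set $O$ if $u=0$ outside $\Omega$ and $\Delta^mu=0$ in $\Omega\cap O$. If $0\in\partial\Omega$, then $u$ vanishes on half of $B_1$, and so $\|u\|_{m,B_1}\lesssim|u|_{m,B_1}$.

\subsection{Convex cones}
\begin{lemma}\label{lem:pencil}
In problem {\rm(D)}, let $G$ be a hemisphere if $n\ge3$, and an arc of length less than $\pi$ if $n=2$. There is $\beta\in(1,2]$ such that
\begin{equation}\label{numrange}
|\langle\cA(\mu)\phi,\phi\rangle|\gtrsim\|\phi\|_{(\mu)}^2,\qquad\forall\,\phi\in H_0^m(G),\quad0\le\Re\mu\le\beta .
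\end{equation}
\end{lemma}
\begin{proof}
Let $\phi\ne0$, and let $w_k$ be the squared $L^2$ norm of its component among the spherical harmonics of degree $k$. With $\nu_k=k+n/2-1$, the polar form of the Laplacian gives
\[
p_\phi(\mu):=\langle\cA(\mu)\phi,\phi\rangle=\sum_{k\ge0}w_k\prod_{j=0}^{m-1}\bigl(\nu_k^2-(\mu+m-1-2j)^2\bigr).
\]
This is an even polynomial of degree $2m$ with leading coefficient $(-1)^m\|\phi\|^2$.

We first show that $p_\phi(1)>0$. Consider the hemisphere, for any $n\ge2$. If $\mu>0$ is an eigenvalue with eigenfunction $\phi$, then $r^{m-n/2+\mu}\phi$ is a null solution for the half-space near $0$. It is smooth up to the boundary and homogeneous, hence a polynomial divisible by $x_n^m$. Thus $\mu\ge n/2$. For real $\mu$ the operator $\cA(\mu)$ is self-adjoint, and $\cA(0)$ is positive definite. By continuity $\cA(\mu)$ is positive definite for $0\le\mu<n/2$ and semidefinite for $\mu=n/2$. This settles $n\ge3$. If $n=2$ and $p_\phi(1)=0$, then $\phi$ lies in the kernel of $\cA(1)$ on the half-circle. It is then analytic there and vanishes on an interval, which is impossible.

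Now let $\mu=1+i\tau$ with $\tau\ne0$. The factors of the product are $\nu_k^2-(m-2j+i\tau)^2$. None is zero, and for $1\le j\le m-1$ those with indices $j$ and $m-j$ are complex conjugates; a middle factor equals $\nu_k^2+\tau^2$. Hence
\[
\Im p_\phi(1+i\tau)=-2m\tau\sum_kw_k\prod_{j=1}^{m-1}\bigl|\nu_k^2-(m-2j+i\tau)^2\bigr|\ne0 .
\]
For every $c\ge0$, the curve $\tau\mapsto p_\phi(1+i\tau)+c$ therefore avoids $(-\infty,0]$. It behaves like $\tau^{2m}\|\phi\|^2$ at both ends, so its argument has total increment zero. By the argument principle, exactly $m$ zeros of $p_\phi+c$ lie in $\Re\mu>1$. By evenness the other $m$ lie in $\Re\mu<-1$. Consequently
\begin{equation}\label{nozero}
p_\phi(\mu)+c\ne0\qquad\text{for }\phi\ne0,\ c\ge0,\ |\Re\mu|\le1 .
\end{equation}

If the lemma fails, there are $\mu_j$ with $0\le\Re\mu_j\le1+1/j$ and $\phi_j$ with $\|\phi_j\|_{(\mu_j)}=1$ and $p_{\phi_j}(\mu_j)\to0$. By \eqref{coercive} the $\mu_j$ are bounded. Along a subsequence, $\mu_j\to\mu$, $\phi_j\rightharpoonup\phi$, and $p_{\phi_j}(0)\to p_\phi(0)+c$, where $c\ge0$, and $c>0$ if $\phi=0$. Since $\cA(\mu)-\cA(0)$ is compact, $p_\phi(\mu)+c=0$. So $\phi\neq0$, and this contradicts \eqref{nozero}.
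\end{proof}

Since \eqref{numrange} passes to subspaces, it bounds $\cA(\mu)^{-1}$ uniformly for all smaller cones.

\begin{lemma}\label{lem:spine}
Let $\vartheta<\frac12$. There are $\beta>1$ and $C$ such that, for every open convex cone $K\subset\R^d$ with $\Theta(0,1)\le\vartheta$ and spine $L$, every null solution $u$ in $B_1$ satisfies
\[
|u|_{m,B_{1/2}\cap N_t(L)}\le Ct^\beta|u|_{m,B_1},\qquad t>0 .
\]
\end{lemma}
\begin{proof}
Write $K=K'\times L$ with variables $(y,z)$ and $K'\subset\R^n$. Then $n\ge2$, the cone $K'$ lies in a half-space, and its opening is at most $2\pi\vartheta$ if $n=2$. Choose $\beta$ by Lemma~\ref{lem:pencil} for all $2\le n\le d$.

Difference quotients along $L$ and Caccioppoli's inequality give $\|\partial_z^\alpha u\|_{m,B_{3/4}}\le C_\alpha|u|_{m,B_1}$ for every $\alpha$. Take a cutoff $\chi_1(y)\chi_2(z)$ supported in $B_{3/4}$ and equal to $1$ on $B_{1/2}$. Let $w=\partial_z^\alpha u$ with $|\alpha|\le m$. For fixed $z\in\operatorname{supp}\chi_2$ and a test function $v$ on $K'$, the equation gives
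\[
(\nabla_y^mw,\nabla_y^m(\chi_1v))=-\sum_{k<m}\binom mk\bigl(\nabla_y^k(-\Delta_z)^{m-k}w,\nabla_y^k(\chi_1v)\bigr).
\]
Insert the weights $|y|^{-1}$ and $|y|$ in the two factors on the right, and apply the Poincar\'e inequality on spheres to the first. Moving $\chi_1$ from $v$ to $w$ produces only terms supported in $\frac12\le|y|\le\frac34$. As $\beta\le2$, we get
\[
|a(\chi_1w(\cdot,z),v)|\lesssim\sum_{k\le m}\|\Delta_z^kw(\cdot,z)\|_{m}\,\|v\|_{V_\beta},
\]
with the norms taken over the slice of $B_{3/4}$. Lemmas~\ref{lem:kondratiev} and~\ref{lem:pencil} bound $\|\chi_1w(\cdot,z)\|_{V_{-\beta}}$ by the same sum. Integrating in $z$ and summing over $\alpha$ gives $\||y|^{-\beta}\nabla^mu\|_{B_{1/2}}\lesssim|u|_{m,B_1}$.
\end{proof}

\begin{lemma}\label{lem:step}
Let $\vartheta<\frac12$. There are $t\in(0,\frac18)$ and $\eta>0$ with the following property. Let $\Omega\in\cK$, and let $S\subset\partial\Omega$ consist of points with $\Theta(x,1)\le\vartheta$ and $\Theta(x,1)-\Theta(x,2)\le\eta$. Then every null solution in $N_1(S)$ satisfies
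\[
|u|_{m,N_t(S)}\le\tfrac t2\,|u|_{m,N_1(S)} .
\]
\end{lemma}
\begin{proof}
If $\{x_i\}$ is a maximal $\frac14$-separated subset of $S$, the balls $B_{1/2}(x_i)$ cover $N_t(S)$ and the balls $B_1(x_i)$ have bounded overlap. So it suffices to prove, for a small $c=c(d)$ and $0\in S$, that
\[
|u|_{m,B_{1/2}\cap N_t(S)}\le ct|u|_{m,B_1}.
\]
Fix $t$ with $C(2t)^\beta<ct$, where $C$ and $\beta$ come from Lemma~\ref{lem:spine}. Suppose the inequality fails for $\Omega^j,S^j,u^j$ with $\eta=1/j$ and $|u^j|_{m,B_1}=1$. By (C2) we may assume $\Omega^j\to\Omega$ and $u^j\rightharpoonup u$ in $H^m(B_1)$, and $u$ is a null solution for $\Omega$. For $\chi\in C_0^\infty(B_1)$, testing with $\chi u^j$ and $\chi u$ and using Rellich's theorem gives $\int\chi|\nabla^mu^j|^2\to\int\chi|\nabla^mu|^2$. Thus the convergence is strong in $H^m(B_{1/2})$.

By (C1), $\Omega$ coincides in $B_2$ with a cone with $\Theta(0,1)\le\vartheta$, whose spine $L$ contains all accumulation points of $S^j\cap B_{3/4}$. Hence $B_{1/2}\cap N_t(S^j)\subset N_{2t}(L)$ for large $j$. In the limit $|u|_{m,B_{1/2}\cap N_{2t}(L)}\ge ct$, contradicting Lemma~\ref{lem:spine}.
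\end{proof}

\subsection{Nearly flat boundaries}
The constant in the next lemma does not depend on the size of the curvature. Only its sign is used.

\begin{lemma}\label{lem:flat}
There is $\vartheta=\vartheta(m,d)<\frac12$ such that, if $\Omega$ is smooth, bounded and convex, $0\in\partial\Omega$ and $\Theta(0,1)>\vartheta$, then the solution of \eqref{poly} satisfies
\[
|u|_{m+1,\Omega_{1/4}}\le C(m,d)\Lambda,\qquad\Lambda:=\|F\|_{\Omega_1}+|u|_{m,\Omega_1}.
\]
\end{lemma}
\begin{proof}
Let $\varepsilon>0$ be small. By (C3) we may assume that $\Omega$ coincides in $B_{1/2}$ with $\Omega'=\{x_d>\psi(x')\}$, where $\psi$ is $\varepsilon$-Lipschitz on $\R^{d-1}$, and smooth and convex for $|x'|<\frac12$. Classical regularity gives $u\in H^{m+1}(\Omega)$. Replace $u$ by $\chi u$, where $\chi\in C_0^\infty(B_{1/2})$ equals $1$ on $B_{1/4}$. After one integration by parts in the commutator terms,
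\begin{equation}\label{flat0}
|(\div\nabla^mu,\nabla^{m-1}v)|\lesssim\Lambda|v|_{m-1},\qquad\forall\,v\in C_0^\infty(\Omega').
\end{equation}

\emph{Flattening.} With a mollifier $\varphi$, the map $\Phi(x)=(x',x_d+\psi*\varphi_{x_d}(x'))$ is a diffeomorphism of $\R^d_+$ onto $\Omega'$, and $|\nabla^k(\Phi-\mathrm{id})|\lesssim\varepsilon x_d^{1-k}$ for $k\ge1$. Put
\[
S=(\nabla^mu)\circ\Phi,\qquad E=\nabla S-(\nabla^{m+1}u)\circ\Phi,\qquad R=\|\nabla S\|.
\]
Then $R$ is comparable to $|u|_{m+1}$, the tensors $S$ and $\nabla S-E$ are symmetric, and $\|E\|\lesssim\varepsilon R$. For $v\in C_0^\infty(\R^d_+)$, Hardy's inequality gives $\|\nabla^{m-1}(v\circ\Phi^{-1})\circ\Phi-\nabla^{m-1}v\|\lesssim\varepsilon|v|_{m-1}$. Hence \eqref{flat0} implies
\begin{equation}\label{flat1}
\div^mS=\div^{m-1}F_1\quad\text{in }\R^d_+,\qquad\|F_1\|\lesssim\Lambda+\varepsilon R .
\end{equation}

\emph{Boundary values.} Tangential derivatives of $\nabla^{m-1}u$ vanish on the boundary. By symmetry, $S=b\,(-\nabla\psi,1)^{\otimes m}$ on $\{x_d=0\}$ for a scalar function $b$. Put $c=-b\nabla\psi$. Both $b$ and $c$ consist of components of $S$, so their $H^{1/2}$ seminorms are $O(R)$. A component with $k\ge2$ indices different from $d$ has the form $c_{i_1}\cdots c_{i_k}/b^{k-1}$. This function of $(b,c)$ is $C\varepsilon$-Lipschitz on the double cone $\{|c|\le\varepsilon|b|\}$. Writing $S^\flat$ for the collection of these components, we obtain
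\begin{equation}\label{flat2}
|S^\flat(\cdot,0)|_{H^{1/2}}\lesssim\varepsilon R,\qquad
\langle\nabla b,c\rangle=\tfrac12\int b^2\Delta\psi\,dx'\ge0 .
\end{equation}
The identity is an integration by parts for smooth $b$, and extends to $b\in H^{1/2}$ by density.

\emph{A problem on the half-line.} Take the Fourier transform in $x'$. By rotation and scaling we may assume that the frequency is $e_1$. Write $\partial=d/dx_d$, and for $0\le k\le m$ let $U_k=i^{k-m}\hat S_{1\cdots1d\cdots d}$, with $k$ indices equal to $d$. Set
\[
\delta=\|\hat E\|+\|\hat F_1\|+|\hat S^\flat(0)|,
\]
with norms over $(0,\infty)$. The symmetry of $\nabla S-E$ shows that $\partial U_k-U_{k+1}=O(\delta)$ in $L^2$ for $k<m$. It also shows that the components of $\hat S$ with an index outside $\{1,d\}$ are $O(\delta)$ in $H^1$.

It follows that for $0\le j,k\le m$ the distribution $\partial^jU_k$ depends only on $j+k$, up to $O(\delta)$ in $H^{1-m}$. Put $W=\sum_k\binom mkU_k$. From $(1-s)^m(1+s)^m=(1-s^2)^m$ and \eqref{flat1},
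\[
(1-\partial)^mW=\sum_k\binom mk(-\partial)^kU_k+O(\delta)=O(\delta)\quad\text{in }H^{1-m}.
\]
Since $1-\partial:H^j(0,\infty)\to H^{j-1}(0,\infty)$ is an isomorphism for every integer $j$, we get $\|W\|_1\lesssim\delta$. As $U_k(0)=O(\delta)$ for $k\le m-2$, this gives
\[
U_m(0)+mU_{m-1}(0)=O(\delta).
\]
Moreover, $(U_0,\dots,U_{m-1})$ solves a first order system with characteristic polynomial $(s+1)^m$ and a right-hand side of size $O(\delta)$ in $L^2$. Thus $\|\hat S\|_1\lesssim\delta+|U_{m-1}(0)|$. Combining the last two relations,
\[
\|\hat S\|_1^2\le C\delta^2-C'\Re\bigl(U_m(0)\overline{U_{m-1}(0)}\bigr)
=C\delta^2-C'\Re\bigl(\widehat{\nabla b}\cdot\overline{\hat c}\,\bigr),\qquad C'>0 .
\]
Undo the scaling and integrate over all frequencies. By \eqref{flat1} and \eqref{flat2}, $R^2\lesssim\Lambda^2+\varepsilon^2R^2$. For small $\varepsilon$ this proves the lemma.
\end{proof}

\subsection{General convex domains}
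\begin{theorem}\label{thm:poly}
Let $m\ge1$, $d\ge2$, and let $\Omega\subset\R^d$ be a bounded convex domain. If $u\in H_0^m(\Omega)$ and $\Delta^mu\in H^{1-m}(\Omega)$, then $u\in H^{m+1}(\Omega)$ and
\[
\|u\|_{m+1}\le C\|\Delta^mu\|_{1-m}.
\]
The constant depends only on $m$, $d$, and the diameter and inradius of $\Omega$.
\end{theorem}
\begin{proof}
Exhaust $\Omega$ by smooth convex domains. They belong to one class $\cK$, and the solutions of \eqref{poly} on them converge weakly to $u$. So it suffices to prove $|u|_{m+1}\lesssim\|F\|$ for smooth $\Omega$, with a constant of the stated kind.

Take $\vartheta$ from Lemma~\ref{lem:flat}, and then $t$ and $\eta$ from Lemma~\ref{lem:step}. For $k\ge0$ put
\[
\Sigma_k=\{x\in\partial\Omega:\Theta(x,t^k)\le\vartheta\},\qquad O_k=N_{t^k}(\Sigma_k),
\]
and let $O_{-1}=O_{-2}=\R^d$. These sets decrease with $k$, and $\Omega\cap\bigcap_kO_k=\emptyset$.

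\emph{Decay of null solutions.} Let $0\le j<k$, and let $v$ be a null solution in $O_j$. Call $i\in\{j,\dots,k-1\}$ bad for $x\in\Sigma_k$ if $\Theta(x,t^i)-\Theta(x,2t^i)>\eta$. By monotonicity each $x$ has at most $N=\lceil1/\eta\rceil$ bad indices. Group the points of $\Sigma_k$ according to their set of bad indices. There are at most $(k-j+1)^N$ groups. For each group $S$, apply Lemma~\ref{lem:step} at scale $t^i$ for every $i$ that is not bad, and use $N_{t^{i+1}}(S)\subset N_{t^i}(S)$ for the others. Summing over the groups,
\begin{equation}\label{decay}
|v|_{m,O_k}\le(k-j+1)^N(t/2)^{k-j-N}|v|_{m,O_j}\lesssim(3t/4)^{k-j}|v|_{m,O_j}.
\end{equation}

\emph{A weighted estimate.} Write $u=\sum_{j\ge0}u_j$, where $u_j$ solves \eqref{poly} with $F_j=F1_{O_{j-1}\setminus O_j}$. Since $\rho\lesssim t^j$ on the support of $F_j$, Hardy's inequality gives $|u_j|_m\lesssim t^j\|F_j\|$. Also $u_j$ is a null solution in $O_j$. Using \eqref{decay} when $k>j$, we find $t^{-k}|u_j|_{m,O_k}\lesssim(3/4)^{|k-j|}\|F_j\|$ for all $j$ and $k$. Young's convolution inequality yields
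\begin{equation}\label{weighted}
\sum_{k\ge-2}t^{-2k}|u|_{m,O_k}^2\lesssim\|F\|^2 .
\end{equation}

\emph{Conclusion.} Let $k\ge0$, $x\in\Omega\cap(O_{k-1}\setminus O_k)$ and $r=t^k/48$. If $B_{2r}(x)\not\subset\Omega$, there is $y\in\partial\Omega\setminus\Sigma_k$ with $|x-y|<2r$, and Lemma~\ref{lem:flat} applies in $B_{12r}(y)$. Otherwise we use the interior estimate. In both cases
\[
|u|_{m+1,\Omega_r(x)}\lesssim\|F\|_{B_{24r}(x)}+t^{-k}|u|_{m,B_{24r}(x)},
\]
and $B_{24r}(x)\subset O_{k-2}\setminus O_{k+1}$. Square, sum over a maximal $r$-separated set of such points $x$, and then sum over $k$. By \eqref{weighted}, $|u|_{m+1}^2\lesssim\|F\|^2$.
\end{proof}

\section{Gaffney Inequality for Traceless Tensors}\label{sec:gaffney}
In this section $d=3$, and we prove \eqref{H2}. For a traceless field $\bq$ and a unit vector $e$, put
\begin{gather*}
\cL\bq=(\div\bq,\sym\curl\bq),\qquad
\partial_e^\sharp\bq=(\partial_e\bq,\ e\cdot\div\bq^{\intercal}),\\
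\cN(\bq)=|\nabla\bq|^2-|\curl\bq|^2=\sum_{i,j,k}q_{ij,k}\overline{q_{ik,j}} .
\end{gather*}
Let $D$ be a bounded convex domain. The classical Gaffney inequality \cite[Theorem 2.17 and its proof]{ABDG}, applied to each row, says that
\begin{equation}\label{gaffneyrow}
\int_D\cN(\bq)\le\|\div\bq\|_D^2\qquad\text{if }\bq\in H^1(D;\mathbb T),\ \bq\bn=0 .
\end{equation}
From the exactness of the Hessian and divdiv complexes \cite{PaulyZulehner,ArnoldHu} we use three facts. The kernel of $\sym\curl$ in $L^2(D;\mathbb T)$ is $\dev\grad H^1(D;\R^3)$. If $\sym\curl\bq\in L^2$, then $\sym\curl\bq=\sym\curl\bz$ for some $\bz\in H^1(D;\mathbb T)$. If $\bq\in H_0(\div,D;\mathbb T)$, then $\div\bq=\div\bz_0$ for some $\bz_0\in H_0^1(D;\mathbb T)$. Both potentials can be chosen boundedly.

Let $P_D$ be the orthogonal projection of $L^2(D;\mathbb T)$ onto $(\dev\grad H^1(D;\R^3))^\perp$. Its range consists of the divergence-free fields in $H_0(\div,D;\mathbb T)$. Applying the second fact to $\bq-\bz_0$, we see that every $\bq\in X(D)$ has the form
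\begin{equation}\label{decomp}
\bq=\bz_0+P_D\bz,\qquad\|\bz_0\|_{1,D}+\|\bz\|_{1,D}\le C(D)\|\cL\bq\|_D .
\end{equation}

\subsection{A pointwise identity}
\begin{lemma}\label{lem:algebra}
Let $\bq$ be traceless, with $\cL\bq=0$ at a given point. In any orthonormal frame, with $a,b\in\{1,2\}$, put
\[
\zeta=\tfrac12\div\bq^{\intercal},\quad A_a=q_{aa,a},\quad Y_a=q_{3a,3},\quad Z_a=q_{a3,3},\quad\Gamma_a=q_{33,a}.
\]
Then at this point $\zeta_a=Y_a-\Gamma_a$, and
\begin{equation}\label{identity}
\begin{aligned}
\cN(\bq)={}&\sum_{a,b}\bigl(2|q_{ab,3}|^2+|q_{3a,b}|^2\bigr)+|q_{33,3}|^2-2\Re(q_{33,3}\overline{\zeta_3})\\
&+\bigl|2A+\tfrac12(Z+3\Gamma-Y)\bigr|^2+2|Z|^2+4|\Gamma|^2-\tfrac14|Z+3\Gamma-Y|^2 .
\end{aligned}
\end{equation}
Moreover, there are absolute constants $C_1,C_2>0$ such that, for all traceless fields and all unit vectors $e$,
\begin{equation}\label{pointwise}
|\nabla\bq|^2\le C_1\cN(\bq)+C_2\bigl(|\cL\bq|^2+|\partial_e^\sharp\bq|^2\bigr).
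\end{equation}
\end{lemma}
\begin{proof}
Since $\curl\bq$ is skew, $q_{ij,k}-q_{ik,j}=\delta_{ik}\zeta_j-\delta_{ij}\zeta_k$ for some vector $\zeta$, and contracting $i$ with $j$ identifies $\zeta$. In particular $\zeta_a=Y_a-\Gamma_a$. The terms of $\cN(\bq)$ with three distinct indices equal $|q_{ij,k}|^2$. Using $q_{ik,i}=q_{ii,k}+\zeta_k$ for $i\ne k$ and $\operatorname{tr}\bq=0$, the other terms add up to $Q_1+Q_2+Q_3$, where
\[
Q_k=\sum_j|q_{kj,j}|^2+2\sum_{i\ne k}|q_{ii,k}|^2-2\Re(q_{kk,k}\overline{\zeta_k}).
\]
The divergence and trace conditions give $q_{12,2}=-A_1-Z_1$ and $q_{22,1}=-A_1-\Gamma_1$. Hence
\[
Q_1=4|A_1|^2+2\Re\bigl(\overline{A_1}(Z_1+3\Gamma_1-Y_1)\bigr)+2|Z_1|^2+4|\Gamma_1|^2,
\]
and similarly for $Q_2$. This proves \eqref{identity}.

If in addition $\partial_{e_3}^\sharp\bq=0$, then $\cN(\bq)=\sum|q_{3a,b}|^2+|2A+\frac32\Gamma|^2+\frac74|\Gamma|^2$. When this vanishes, $A=\Gamma=0$ and $\zeta=0$. Then $q_{ij,k}$ is symmetric in $j,k$, and the relations above give $\nabla\bq=0$. So, as a quadratic form in $\nabla\bq$, $\cN$ is positive definite on the common kernel of $\cL$ and $\partial_e^\sharp$. This is equivalent to \eqref{pointwise}.
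\end{proof}

For a gradient $\nabla\bq=M\otimes\xi$ with real $M\in\mathbb T$ we have $\cN(\bq)=|\div\bq|^2$, and we can choose $e$ orthogonal to $\xi$ and $M^{\intercal}\xi$. Thus \eqref{pointwise} shows that $\cL$ has an injective symbol, and the usual interior $H^1$ estimate holds for $\cL$.

\subsection{An a priori estimate}
We control $\partial_e^\sharp\bq$ in a direction $e$ along which the domain is almost a cylinder.

\begin{lemma}\label{lem:direction}
There is $C_0$, and for each $t>0$ there is $C_t$, with the following property. Let $\Omega\in\cK$, $0\in\partial\Omega$, $|e|=1$ and $b=\int_{\partial\Omega\cap B_1}|e\cdot\bn|$. If $\bq\in H^1(\Omega_1;\mathbb T)$ has mean value $\bar\bq$ and $\bq\bn=0$ on $\partial\Omega\cap B_1$, then
\[
\int_{\Omega_{1/2}\cap\{\rho>t\}}|\partial_e^\sharp\bq|^2\le C_0\|\bq-\bar\bq\|_{\Omega_1}^2+C_t\bigl(\|\rho^{1/4}\cL\bq\|_{\Omega_1}^2+b^2\|\bq\|_{\Omega_1}^2\bigr).
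\]
\end{lemma}
\begin{proof}
Fix $t$. Suppose the inequality fails with $C_t=j$ for $\Omega^j,e_j,b_j,\bq^j$, normalized so that the left-hand side is $1$. Then
\[
C_0\|\bq^j-\bar\bq^j\|^2\le1,\qquad\|\rho^{1/4}\cL\bq^j\|\to0,\qquad b_j\|\bq^j\|\to0 .
\]
The interior estimate bounds $\|\bq^j\|$ from below. Hence $b_j\to0$ and $b_j|\bar\bq^j|\to0$. We may assume that $\Omega^j\to\Omega$, $e_j\to e$, and that the zero extensions of $\bq^j-\bar\bq^j$ converge weakly in $L^2(B_1)$ to some $\bq$. Then $\cL\bq=0$ in $\Omega_1$. By the interior estimate and Rellich's theorem, the convergence is strong in $H^1$ on compact subsets of $\Omega_1$. Therefore
\begin{equation}\label{contra}
C_0\|\bq\|_{\Omega_1}^2\le1\le\|\partial_e^\sharp\bq\|_{\Omega_{1/2}}^2 .
\end{equation}

Since $b_j\to0$, we have $\partial_e1_\Omega=0$ in $B_1$. For $\bw\in C_0^\infty(B_1;\R^3)$,
\[
(\bq^j-\bar\bq^j,\grad\partial_{e_j}\bw)_{\Omega^j}=-(\div\bq^j,\partial_{e_j}\bw)_{\Omega^j}-\int_{\partial\Omega^j}(\bar\bq^j:\grad\bw)\,e_j\cdot\bn\ \to\ 0,
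\]
because $\int_{\Omega^j_1}\rho^{-1/2}$ is bounded. So $(\bq,\grad\partial_e\bw)_\Omega=0$.

By \eqref{korn}, $\bq=\dev\grad\bv$ with $\|\bv\|_{1,\Omega_1}\lesssim\|\bq\|_{\Omega_1}$. For small $h$, the difference quotient $\bv_h=(\bv(\cdot+he)-\bv)/h$ then satisfies $(\dev\grad\bv_h,\grad\bw)_\Omega=0$ for all $\bw$ supported in $B_{3/4}$. Testing with $\chi^2\bv_h$ for a cutoff $\chi$ and using \eqref{korn}, we get $\|\bv_h\|_{1,\Omega_{1/2}}\lesssim\|\bv_h\|_{\Omega_{3/4}}\lesssim\|\bq\|_{\Omega_1}$. Now $\partial_e^\sharp\bq=(\dev\grad\partial_e\bv,\frac23\div\partial_e\bv)$. Thus $\|\partial_e^\sharp\bq\|_{\Omega_{1/2}}^2\le C\|\bq\|_{\Omega_1}^2$ with $C$ independent of $t$ and $C_0$. For $C_0=2C$ this contradicts \eqref{contra}.
\end{proof}

Now let $\Omega=\{x_3>\psi(x')\}$, where $\psi$ is convex with Lipschitz constant $\ell$. All dilates of $\Omega$ lie in one class $\cK$. Fix an even mollifier $\varphi\ge0$ on $\R^2$ that is positive for $|x'|\le2$, and put
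\[
\psi_k=\psi*\varphi_{2^{-k}},\qquad M_k(\bq)=\sup_{x\in\partial\Omega}2^k\|\bq\|_{\Omega_{2^{-k}}(x)},\qquad k\in\mathbb Z .
\]
We have
\begin{equation}\label{embedding}
\sum_kM_k(\bz)^2\le C(\ell)|\bz|_1^2,\qquad\forall\,\bz\in H^1(\Omega;\mathbb T).
\end{equation}
To see this, extend $\bz$ to $\R^3$ by reflection and let $\bz_l$ be its part with frequencies $2^l\le|\xi|<2^{l+1}$. Since $\|\bz_l\|_{L^\infty}\lesssim2^{3l/2}\|\bz_l\|$, we get $M_k(\bz)\lesssim\sum_l2^{-|k-l|/2}|\bz_l|_1$, and Young's inequality applies.

\begin{lemma}\label{lem:apriori}
Assume that $\psi$ is smooth. Let $\bq\in H^1(\Omega;\mathbb T)$ have bounded support and satisfy $\bq\bn=0$. Let $\kappa_k$ be the integral of $\det\nabla^2\psi_k$ over the $2^{1-k}$-neighborhood of the projection of $\operatorname{supp}\bq$ to $\R^2$. Then $\kappa_k\le\pi\ell^2$ and
\[
|\bq|_1^2\le C(\ell)\Bigl(\|\cL\bq\|^2+\sum_{k\in\mathbb Z}\kappa_kM_k(\bq)^2\Bigr).
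\]
\end{lemma}
\begin{proof}
The number $\kappa_k$ is the area of a subset of the range of $\nabla\psi_k$, so $\kappa_k\le\pi\ell^2$.

Fix $r=2^{-k}$ and a maximal $r/4$-separated set $\{x_i\}\subset\partial\Omega$. Let $B_i'\subset\R^2$ be the disk with center $x_i'$ and radius $r$, and put $H_i=\int_{B_i'}\nabla^2\psi$. Let $a$ be a unit eigenvector for the smaller eigenvalue of $H_i$. By convexity $|\nabla\partial_a\psi|^2\le\partial_a^2\psi\,\Delta\psi$. If $c$ is the mean value of $\partial_a\psi$ on $B_i'$, the Poincar\'e and Cauchy--Schwarz inequalities give
\[
\int_{B_i'}|\partial_a\psi-c|\lesssim r\int_{B_i'}|\nabla\partial_a\psi|\le r(2\det H_i)^{1/2}.
\]
Let $e_i$ be the unit vector along $(a,c)$ and $b_i=r^{-2}\int_{\partial\Omega\cap B_r(x_i)}|e_i\cdot\bn|$. On $B_i'$ we have $\nabla^2\psi_k\gtrsim r^{-2}H_i$ as quadratic forms. Hence
\[
b_i^2\lesssim r^{-2}\det H_i\lesssim\int_{B_i'}\det\nabla^2\psi_k .
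\]
The disks have bounded overlap. So $\sum b_i^2\lesssim\kappa_k$, the sum being over the balls $B_r(x_i)$ that meet $\operatorname{supp}\bq$.

Apply Lemma~\ref{lem:direction} in each $B_r(x_i)$ with direction $e_i$, and use the first inequality in \eqref{korn}. The balls $B_{r/2}(x_i)$ cover $\{\rho<r/4\}$, so
\begin{align*}
\int_{tr<\rho<r/4}\min_{|e|=1}|\partial_e^\sharp\bq|^2\lesssim{}&\int_{\rho<r}(\rho/r)^2|\nabla\bq|^2\\
&+C_t\int_{\rho<r}(\rho/r)^{1/2}|\cL\bq|^2+C_t\kappa_kM_k(\bq)^2 .
\end{align*}
Sum over $k\in\mathbb Z$. On the left each point is counted at least $\log_2(1/t)-3$ times, while the weights on the right have bounded sums. Thus
\[
\bigl(\log_2(1/t)-3\bigr)\int_\Omega\min_{|e|=1}|\partial_e^\sharp\bq|^2\lesssim|\bq|_1^2+C_t\Bigl(\|\cL\bq\|^2+\sum_k\kappa_kM_k(\bq)^2\Bigr).
\]
Insert this and \eqref{gaffneyrow} into the integral of \eqref{pointwise}. For small $t$ the term $|\bq|_1^2$ is absorbed.
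\end{proof}

For nonsmooth $\psi$ we use the following approximation. Suppose that $\psi(0)=0$ and that $\bq\in X(\Omega)$ is supported in $B_1$. Write $\bq=\bz_0+P_D\bz$ on $D=\Omega_4$ by \eqref{decomp}, and extend $\bz$ to $H^1(\R^3;\mathbb T)$. Let $\Omega^j\subset\Omega$ be the epigraph of $\psi_j\ge\psi$, and put
\[
\bq^j=P_{\Omega^j\cap B_4}\bz .
\]
Any weak limit $\tilde\bq$ of the zero extensions of $\bq^j$ is orthogonal to $\dev\grad H^1(D;\R^3)$ and satisfies $\sym\curl(\tilde\bq-\bz)=0$. Hence $\bq^j\rightharpoonup P_D\bz$.

Let $\chi\in C_0^\infty(B_2)$. We have $\bq^j=\bz+\dev\grad\bv^j$, where $\bv^j$ solves a coercive Neumann problem. As $\partial\Omega^j$ is smooth, classical regularity gives $\chi\bq^j\in H^1$. Also $\cL\bq^j=(0,\sym\curl\bz)$ and $M_k(\chi\bq^j)\lesssim2^k\|\bz\|$. For any $k_0$, Lemma~\ref{lem:apriori} on $\Omega^j$ therefore gives
\begin{equation}\label{approx}
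|\chi\bq^j|_{1,\Omega^j}^2\le C(\ell,\chi,k_0)\|\bz\|_1^2+C(\ell)\sum_{k\ge k_0}\kappa_k^jM_k(\chi\bq^j)^2,
\end{equation}
where $\kappa_k^j$ and $M_k$ refer to $\Omega^j$. If the left-hand side stays bounded as $j\to\infty$, then $\chi\bq\in H^1(\Omega;\mathbb T)$.

\subsection{Convex cones}
Every open convex cone $K\ne\R^3$ is, after a rotation, the epigraph of a convex function $\psi$ that is positively homogeneous of degree one.

\begin{lemma}\label{lem:offvertex}
If $\bq\in X(K)$ is supported in $B_1$, then $\bq$ is of class $H^1$ near every point of $\overline K\setminus\{0\}$.
\end{lemma}
\begin{proof}
By interior regularity it suffices to consider $\chi\bq$ with $\chi$ supported away from the $x_3$-axis. The subgradients of $\psi$ at nonzero points lie on the boundary of the convex set $\partial\psi(0)$, so the Monge--Amp\`ere measure of $\psi$ is concentrated at $0$. Monge--Amp\`ere measures converge weakly under uniform convergence of convex functions. Hence $\kappa_k^j\to0$ as $j,k\to\infty$. For large $k_0$ and $j$, the sum in \eqref{approx} is absorbed by means of \eqref{embedding}.
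\end{proof}

\begin{lemma}\label{lem:line}
The pencil of problem {\rm(N)} has no eigenvalue with $\Re\mu=1$.
\end{lemma}
\begin{proof}
Let $\bv$ be a solution that is homogeneous of degree $\lambda=\mu-\frac12$, so that $\Re\lambda=\frac12$. The fields $\bq=\dev\grad\bv$ and $\theta=\frac13\div\bv$ are homogeneous of degree $s=\lambda-1=-\bar\lambda$. We have $\cL\bq=0$ and $\bq\bn=0$, and the vector $\zeta$ of Lemma~\ref{lem:algebra} is $\nabla\theta$. By Lemma~\ref{lem:offvertex}, $\bq$ and $\theta$ belong to $H^1(G)$.

Apply \eqref{gaffneyrow} to $\bq$ times a radial cutoff that equals $1$ on $[1,R]$ and vanishes outside $[\frac12,2R]$. Since $\Re s=-\frac12$, the two transition zones contribute $O(1)$, and the middle zone contributes $\log R\int_G\cN(\bq)$. Letting $R\to\infty$ gives $\int_G\cN(\bq)\le0$.

For $x\in G$ define a scalar $\phi$ and tangential vectors $y,z,\gamma$ by
\[
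\phi=x^{\intercal}\bq x,\qquad y=\bq^{\intercal}x-\phi x,\qquad z=\bq x-\phi x,\qquad\nabla_G\theta=s(y-\gamma),
\]
where $\nabla_G$ is the surface gradient. Let $M$ be the tangential $2\times2$ block of $\bq$. In a frame with $e_3=x$, homogeneity gives $\partial_3\bq=s\bq$ and $\zeta_3=s\theta$. Thus $Y=sy$, $Z=sz$ and $\Gamma=s\gamma$ in Lemma~\ref{lem:algebra}. Drop $\sum|q_{3a,b}|^2$ and the square containing $A$ in \eqref{identity}, integrate over $G$, and divide by $|s|^2$:
\begin{equation}\label{sphere1}
2\|M\|^2+\Re(\phi,\phi-2\theta)+2\|z\|^2+4\|\gamma\|^2-\tfrac14\|z+3\gamma-y\|^2\le0 .
\end{equation}

Because $\bq$ is traceless, the vector field $\bq^{\intercal}x$ on $K$ is divergence free. It is also tangential to $\partial K$ and homogeneous of degree $\lambda$. Consequently
\[
(\lambda+2)(\phi,f)=(y,\nabla_Gf),\qquad\forall\,f\in H^1(G).
\]
Take $f=\phi-2\theta$ and use $\nabla_G\phi=s\gamma+y+z$. With $\omega=\lambda/(\lambda+2)$ this gives
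\[
(\phi,\phi-2\theta)=\tfrac{1-\omega}2(y,y+z)+\omega(y,2y-3\gamma).
\]
The left-hand side of \eqref{sphere1} therefore equals
\begin{align*}
&2\|M\|^2+\bigl(\tfrac14+\tfrac32\Re\omega\bigr)\|y\|^2+\tfrac12\|\gamma+z\|^2+\tfrac54\|\gamma-z\|^2\\
&\qquad+\Re\Bigl(\tfrac{5-7\omega}4(y,\gamma+z)+\tfrac{1-5\omega}4(y,\gamma-z)\Bigr)\\
&=2\|M\|^2+\tfrac12\bigl\|\gamma+z+\tfrac{5-7\omega}4y\bigr\|^2+\tfrac54\bigl\|\gamma-z+\tfrac{1-5\omega}{10}y\bigr\|^2+c_\lambda\|y\|^2 .
\end{align*}
Here, using $\Re\lambda=\frac12$,
\[
c_\lambda=\frac14+\frac32\Re\omega-\frac{|5-7\omega|^2}{32}-\frac{|1-5\omega|^2}{80}=\frac{57|\lambda|^2+22}{40(|\lambda|^2+6)}>0 .
\]
It follows that $M=0$, $y=z=0$ and $\phi=-\operatorname{tr}M=0$. So $\bq=0$ and $\bv\in\mathrm{RT}$, and homogeneity forces $\bv=0$.
\end{proof}

We call $\bq$ a \emph{null field} in a ball $B$ if $\bq=\dev\grad\bv$ with $\bv\in H^1(\Omega\cap B;\R^3)$, and $(\bq,\grad\bw)_{\Omega\cap B}=0$ for all $\bw\in C_0^\infty(B;\R^3)$.

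\begin{lemma}\label{lem:vertex}
If $\Omega=K$ is a convex cone and $\bq$ is a null field in $B_1$, then $\|\bq\|_{K_t}=o(t)$ as $t\to0$.
\end{lemma}
\begin{proof}
We claim that the power solutions with $0<\Re\mu<1$ are the constants. For a half-space, such a solution lies in $H^1$ near $0$. It is a weak solution there, because a point has zero capacity. So it is smooth up to the boundary, and its degree of homogeneity forces it to be constant.

In general, consider the convex cones $\{x_3>\alpha\psi(x')\}$, $0\le\alpha\le1$. Pull their problems back to the half-space by $x\mapsto(x',x_3+\alpha\psi(x'))$. This map is homogeneous and bi-Lipschitz, so it preserves power solutions and their exponents. The resulting pencils on the hemisphere depend continuously on $\alpha$ in the operator norm and satisfy \eqref{coercive} uniformly. By \eqref{coercive} and Lemma~\ref{lem:line}, they are invertible on the boundary of a fixed rectangle that contains all their eigenvalues with $0\le\Re\mu\le1$. The operator Rouch\'e theorem \cite{GohbergSigal} states that the total algebraic multiplicity inside such a contour is locally constant in $\alpha$. It therefore equals $3$ for all $\alpha$, which proves the claim.

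Apply Lemma~\ref{lem:kondratiev} with $\beta=1$ to $\chi\bv$, where $\chi\in C_0^\infty(B_1)$ equals $1$ near $0$. Up to a constant, $\chi\bv\in V_{-1}$. So $\bq/|x|$ is square integrable near $0$.
\end{proof}

\subsection{General convex domains}
\begin{lemma}\label{lem:morrey}
There is $\nu>0$ such that, for $\Omega\in\cK$, $x\in\partial\Omega$ and $0<s\le r\le1$, every null field in $B_r(x)$ satisfies
\[
\|\bq\|_{\Omega_s(x)}\lesssim(s/r)^{1+\nu}\|\bq\|_{\Omega_r(x)} .
\]
\end{lemma}
\begin{proof}
We may take $x=0$ and $r=1$. Put $f(s)=s^{-1}\|\bq\|_{\Omega_s}$. We claim that there is $\eta\in(0,\frac12)$ such that $\Theta(0,1)-\Theta(0,2)\le\eta$ implies $f(t)\le\frac12f(1)$ for some $t\in[\eta,\frac12]$.

If not, take counterexamples $\Omega^j$, $\bq^j=\dev\grad\bv^j$ with $\eta=1/j$ and $f(1)=1$. By (C2) and \eqref{korn}, we may assume that $\Omega^j\to\Omega$ and that extensions of $\bv^j$ converge weakly in $H^1(B_1)$ to some $\bv$. By (C1), $\Omega$ coincides with a cone in $B_2$, and $\bq=\dev\grad\bv$ is a null field. For $\chi\in C_0^\infty(B_1)$,
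\[
\int_{\Omega^j}\chi|\bq^j|^2=-(\bq^j,\bv^j\otimes\nabla\chi)_{\Omega^j}\to-(\bq,\bv\otimes\nabla\chi)_\Omega=\int_\Omega\chi|\bq|^2 .
\]
Hence $\|\bq\|_{\Omega_t}\ge t/2$ for all $t\le\frac12$, contradicting Lemma~\ref{lem:vertex}.

Starting from $r_0=1$, define radii as follows. If $\Theta(0,r_i)-\Theta(0,2r_i)\le\eta$, the rescaled claim gives $r_{i+1}\in[\eta r_i,r_i/2]$ with $f(r_{i+1})\le\frac12f(r_i)$. Otherwise put $r_{i+1}=r_i/2$, so that $f(r_{i+1})\le2f(r_i)$. By monotonicity of $\Theta$, the second case occurs at most $1/\eta$ times. Thus $f(r_i)\lesssim2^{-i}f(1)$, and the lemma holds with $\eta^\nu=\frac12$.
\end{proof}

\begin{theorem}\label{thm:gaffney}
Let $\Omega\subset\R^3$ be a bounded convex domain. Then $X(\Omega)\subset H^1(\Omega;\mathbb T)$, and
\[
\|\bq\|_1\le C(\Omega)\bigl(\|\div\bq\|+\|\sym\curl\bq\|\bigr),\qquad\forall\,\bq\in X(\Omega).
\]
\end{theorem}
\begin{proof}
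By \eqref{decomp}, $\|\bq\|\lesssim\|\cL\bq\|$. In view of the closed graph theorem, only the inclusion needs proof. Using a partition of unity, interior regularity and scaling, we may assume that $\Omega$ is a convex Lipschitz epigraph and that $\bq$ is supported in $B_1$. Let $\bz$, $\Omega^j$ and $\bq^j$ be as in \eqref{approx}, with $0\le\chi\le1$ and $\chi=1$ on $B_1$. For $k\ge0$ put
\[
m_k=\sup\bigl\{2^k\|\bq^j\|_{\Omega^j_{2^{-k}}(x)}:x\in\partial\Omega^j\cap B_3\bigr\}\ge M_k(\chi\bq^j).
\]
For such $x$ and $B=B_{2^{-k}}(x)$, the difference $\bq^j-P_{\Omega^j\cap B}\bz$ is a null field in $B$, and $\|P_{\Omega^j\cap B}\bz\|\le\|\bz\|_{\Omega^j\cap B}$. By Lemma~\ref{lem:morrey} there are $l\in\mathbb N$ and $C$, independent of $j$ and $k$, with
\[
m_{k+l}\le\tfrac12m_k+CM_k(\bz).
\]
Since also $m_k\le2^k\|\bz\|$, \eqref{embedding} gives $\sum_{k\ge0}m_k^2\lesssim\|\bz\|_1^2$. As $\kappa_k^j\le\pi\ell^2$, the right-hand side of \eqref{approx} with $k_0=0$ is bounded in $j$. Hence $\bq=\chi\bq\in H^1(\Omega;\mathbb T)$.
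\end{proof}

\section{Nonconforming Linear Element Method}\label{sec:fem}
From now on $\Omega\subset\R^3$ is a bounded contractible Lipschitz polyhedron, and $\mathcal T_h$ is a shape-regular tetrahedral mesh of size $h$. Constants depend only on $\Omega$ and the shape regularity unless stated otherwise.

\subsection{The discrete problem}
Let $V_h$ be the space of piecewise linear vector fields whose jumps $[\,\cdot\,]$ have mean zero on interior faces. Let $\mathring V_h^{\mathbb S}$ be the space of piecewise linear symmetric tensors whose jumps have mean zero on all faces, the jump on a boundary face being the trace. A subscript $h$ marks elementwise derivatives, and $Q_h$ is the $L^2$ projection onto piecewise constants. With sums over all faces, put
\[
|v|_{1,h}=\|\nabla_hv\|,\qquad|v|_J^2=\sum_Fh_F^{-1}\|[v]\|_F^2,\qquad\tn{v}_{1,h}^2=|v|_{1,h}^2+|v|_J^2 .
\]
For triples $U=(\bsig,\bp,\br)$ and $W=(\btau,\bq,\bs)$, let $\tn{W}=|\btau|_{1,h}+\|\bq\|+\tn{\bs}_{1,h}$ and
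\begin{align*}
\cB(U,W)={}&(\nabla_h\bsig,\nabla_h\btau)+\sum_Fh_F^{-1}([\br],[\bs])_F\\
&+(\curl_h\btau+\dev\grad_h\bs,\bp)+(\curl_h\bsig+\dev\grad_h\br,\bq).
\end{align*}
Given an approximate load $\bg_h\in L^2(\Omega;\mathbb S)$, the method of \cite{GuHuang} determines $U_h=(\bsig_h,\bp_h,\br_h)$ in $X_h=\mathring V_h^{\mathbb S}\times\mathbb P_0(\mathcal T_h;\mathbb T)\times V_h$ by
\begin{equation}\label{method}
\cB(U_h,W)=(\bg_h,\btau),\qquad\forall\,W=(\btau,\bq,\bs)\in X_h .
\end{equation}

We quote the following from \cite[Lemma 2.1, Theorem 2.6, Lemmas 3.3 and 3.4]{GuHuang}. Problem \eqref{stokes} is well-posed. Its solution has the form $U=(\bsig,\bp,0)$ with $\bsig\in\nabla^2H_0^3(\Omega)$, and $\cB(U,W)=(\bg,\btau)$ for all $W\in H_0^1(\Omega;\mathbb S)\times L^2(\Omega;\mathbb T)\times H^1(\Omega;\R^3)$. The discrete problem is stable:
\begin{equation}\label{stability}
\tn{W}\lesssim\sup_{W'\in X_h}\frac{\cB(W,W')}{\tn{W'}},\qquad\forall\,W\in X_h .
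\end{equation}

\subsection{Error analysis}
With $h_{\mathcal T}$ the piecewise constant mesh size, define
\begin{align*}
E_h(\bg)&=\|\nabla\bsig-Q_h\nabla\bsig\|+\|\bp-Q_h\bp\|+\|h_{\mathcal T}(\bg-Q_h\bg)\|,\\
D_h&=\|\bg-\bg_h\|_{-1}+h\|\bg-\bg_h\| .
\end{align*}
The first two terms of $E_h(\bg)$ are lower bounds for $|\bsig-\bsig_h|_{1,h}$ and $\|\bp-\bp_h\|$.

\begin{lemma}\label{lem:consistency}
For all $W=(\btau,\bq,\bs)\in X_h$,
\[
|\cB(U,W)-(\bg,\btau)|\lesssim E_h(\bg)\,(|\btau|_J+|\bs|_J).
\]
\end{lemma}
\begin{proof}
We use conforming companions $J\btau\in H_0^1(\Omega;\mathbb S)$ and $J\bs\in H^1(\Omega;\R^3)$, as in \cite{CGS,VZ}. They are obtained by averaging at the vertices, with zero boundary values for $\btau$, and then adding face and element bubbles to restore all face and element means. For $v=\btau$ or $v=\bs$, scaling and integration by parts give
\[
\|h_{\mathcal T}^{-1}(v-Jv)\|+|v-Jv|_{1,h}\lesssim|v|_J,\qquad Q_h(v-Jv)=0,\qquad Q_h\nabla_h(v-Jv)=0 .
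\]
Put $\btau'=\btau-J\btau$ and $\bs'=\bs-J\bs$. Subtracting the continuous equation tested with $(J\btau,\bq,J\bs)$, we find
\begin{align*}
\cB(U,W)-(\bg,\btau)={}&(\nabla\bsig-Q_h\nabla\bsig,\nabla_h\btau')-(\bg-Q_h\bg,\btau')\\
&+(\curl_h\btau'+\dev\grad_h\bs',\bp-Q_h\bp).
\end{align*}
The Cauchy--Schwarz inequality finishes the proof.
\end{proof}

\begin{theorem}\label{thm:quasi}
For every $\bg\in L^2(\Omega;\mathbb S)$, without any convexity or regularity assumption,
\[
\tn{U-U_h}\lesssim E_h(\bg)+D_h,\qquad\|\bsig-\bsig_h\|\lesssim\varrho_hE_h(\bg)+D_h,
\]
where $\varrho_h=\sup\{E_h(\hat\bg):\|\hat\bg\|=1\}$.
\end{theorem}
\begin{proof}
The jumps of any $\btau\in\mathring V_h^{\mathbb S}+H_0^1(\Omega;\mathbb S)$ have mean zero, so $|\btau|_J\lesssim|\btau|_{1,h}$. For discrete $\btau$, the splitting $\btau=J\btau+\btau'$ then gives $\|\btau\|\lesssim|\btau|_{1,h}$ and $(\bg-\bg_h,\btau)\lesssim D_h|\btau|_{1,h}$. By \eqref{stability} and linearity we may assume $\bg_h=\bg$.

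The interpolant $I_h\bsig\in\mathring V_h^{\mathbb S}$ defined by face means satisfies $\nabla_hI_h\bsig=Q_h\nabla\bsig$. So $\Pi U=(I_h\bsig,Q_h\bp,0)$ satisfies
\[
\cB(\Pi U-U_h,W)=\cB(U-U_h,W)=\cB(U,W)-(\bg,\btau),\qquad\forall\,W\in X_h .
\]
Lemma~\ref{lem:consistency} and \eqref{stability} give the first estimate.

Let $\hat U$ and $\hat U_h$ be the exact and discrete solutions for a load $\hat\bg$. Since $\cB$ is symmetric,
\begin{align*}
(\hat\bg,\bsig-\bsig_h)&=\cB(\hat U,U)-\cB(\hat U_h,U_h)\\
&=\cB(\hat U-\hat U_h,U-U_h)+\cB(\hat U-\hat U_h,U_h)+\cB(U-U_h,\hat U_h).
\end{align*}
We have $|\bsig_h|_J+|\br_h|_J=|\bsig-\bsig_h|_J+|\br_h|_J\lesssim E_h(\bg)$, and likewise for $\hat U_h$. By the first estimate and Lemma~\ref{lem:consistency}, each of the three terms is $O(E_h(\hat\bg)E_h(\bg))$. Take the supremum over $\|\hat\bg\|=1$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $\Omega$ be a convex polyhedron. For every $\bg\in L^2(\Omega;\mathbb S)$, the solutions of \eqref{stokes} and \eqref{method} satisfy
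\begin{align*}
\|\bsig\|_2+\|\bp\|_1&\lesssim\|\bg\|,\\
|\bsig-\bsig_h|_{1,h}+\|\bp-\bp_h\|+\tn{\br_h}_{1,h}&\lesssim h\|\bg\|+D_h,\\
\|\bsig-\bsig_h\|&\lesssim h^2\|\bg\|+D_h .
\end{align*}
\end{theorem}
\begin{proof}
Write $\bsig=\nabla^2u$ with $u\in H_0^3(\Omega)$. Testing with Hessians gives $(\nabla^3u,\nabla^3v)=(\bg,\nabla^2v)$ for $v\in H_0^3(\Omega)$. Theorem~\ref{thm:poly} with $m=3$ yields $\|\bsig\|_2\lesssim\|\bg\|$. Then $\sym\curl\bp=\bg+\Delta\bsig$ is square integrable and $\div\bp=0$, so Theorem~\ref{thm:gaffney} yields $\|\bp\|_1\lesssim\|\bg\|$. Hence $E_h(\bg)\lesssim h\|\bg\|$ and $\varrho_h\lesssim h$, and Theorem~\ref{thm:quasi} applies.
\end{proof}

\subsection{Necessity of convexity}
\begin{theorem}\label{thm:converse}
Suppose that the polyhedron $\Omega$ is not convex. Then \eqref{H1} and \eqref{H2} both fail. Moreover, there are $\bg\in L^2(\Omega;\mathbb S)$ and $\mu\in(0,1)$ such that, on every quasi-uniform family of meshes,
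\[
|\bsig-\bsig_h|_{1,h}\ge ch^\mu,\qquad\|\bsig-\bsig_h\|\ge ch^{1+\mu}
\]
for some $c>0$ and all small $h$.
\end{theorem}
\begin{proof}
The polyhedron has an edge with interior angle $\alpha\in(\pi,2\pi)$. Use cylindrical coordinates $(r,\theta,x_3)$ along it, with $0<\theta<\alpha$ in $\Omega$. Let $\chi$ be a cutoff with small support that equals $1$ near an interior point of the edge.

The function $w=\chi r^{\pi/\alpha}\sin(\pi\theta/\alpha)$ lies in $H_0^1(\Omega)$, and $\Delta w$ and $\nabla\partial_3w$ are square integrable. Thus $\bq=\curl(w\,e_3\otimes e_3)$ belongs to $H_0(\div,\Omega;\mathbb T)$, and $\curl\bq=e_3\otimes(\nabla\partial_3w-\Delta w\,e_3)$ lies in $L^2$. Since $\pi/\alpha<1$, $\bq\notin H^1$. So \eqref{H2} fails.

Consider problem (D) with $m=3$, $n=2$ and $G=(0,\alpha)$. Let $\phi_0$ equal $\sin^3\theta$ on $(0,\pi)$ and zero elsewhere. Then $\phi_0\in H_0^3(G)$, and $\langle\cA(1)\phi_0,\phi_0\rangle=0$ because $x_2^3$ is triharmonic. However, $\cA(1)\phi_0\ne0$, since $\phi_0$ is not analytic on $G$. So $\cA(1)$ is not positive semidefinite. As $\cA(0)$ is positive definite, there is an eigenvalue $\mu\in(0,1)$, with a real eigenfunction $\phi$.

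Put $u=\chi r^{2+\mu}\phi(\theta)$. Then $u\in H_0^3(\Omega)\setminus H^4(\Omega)$. Also $\Delta^3u\in H^{-2}(\Omega)$, because the commutator of $\Delta^3$ with $\chi$ has order five. Hence $-\Delta^3u=\div\div\bg$ for some $\bg\in L^2(\Omega;\mathbb S)$, and \eqref{H1} fails.

For this load $\bsig=\nabla^2u$. Where $\chi=1$, this field is analytic inside the wedge, independent of $x_3$, nonzero and homogeneous of degree $\mu$. So it is not affine on any ball. At least $c/h$ tetrahedra touch the edge in this region. Each contains a ball of radius $ch$ at distance at least $ch$ from $\partial\Omega$. After translation along the edge and scaling by $1/h$, these balls range over a compact family inside the wedge. On each such tetrahedron $T$, every linear $\btau$ therefore satisfies $|\bsig-\btau|_{1,T}^2\ge ch^{1+2\mu}$ and $\|\bsig-\btau\|_T^2\ge ch^{3+2\mu}$. Summing over $T$ gives the lower bounds.
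\end{proof}

\section{Application to the Triharmonic Equation}\label{sec:tri}
We close with the decoupled method of \cite[Section 4]{GuHuang}. Let $f\in L^2(\Omega)$, and let $u\in H_0^3(\Omega)$ and $w\in H_0^2(\Omega)$ solve $-\Delta^3u=f$ and $\Delta^2w=f$. The solution $U$ of \eqref{stokes} with $\bg=\nabla^2w$ has $\bsig=\nabla^2u$.

Let $\mathring W_h$ be the Morley--Wang--Xu space \cite{WangXu} with vanishing boundary degrees of freedom. One computes $w_h\in\mathring W_h$, then $U_h$ from \eqref{method} with $\bg_h=\nabla_h^2w_h$, and finally $u_h\in\mathring W_h$, where
\[
(\nabla_h^2w_h,\nabla_h^2v)=(f,v),\qquad(\nabla_h^2u_h,\nabla_h^2v)=(\bsig_h,\nabla_h^2v),\qquad\forall\,v\in\mathring W_h .
\]

\begin{theorem}
Let $\Omega$ be a convex polyhedron. For every $f\in L^2(\Omega)$,
\begin{align*}
\tn{U-U_h}+\|\nabla_h^2(u-u_h)\|&\lesssim h\|f\|,\\
\|\bsig-\bsig_h\|+|u-u_h|_{1,h}&\lesssim h^2\|f\| .
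\end{align*}
\end{theorem}
\begin{proof}
Put $R=|\bsig|_2+|\bp|_1+|u|_3+|w|_3+h\|f\|$. By \cite[Theorems 4.3 and 4.4]{GuHuang}, the two left-hand sides are $O(hR)$ and $O(h^2R)$, provided that $R$ is finite, \eqref{H1} and \eqref{H2} hold, and the biharmonic equation has $H^3$ regularity. Theorem~\ref{thm:poly} with $m=2,3$ and Theorem~\ref{thm:gaffney} supply the three regularity properties. In particular $\|w\|_3\lesssim\|f\|$, and Theorem~\ref{thm:main} then gives $R\lesssim\|f\|$.
\end{proof}

\end{document}
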